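\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\fp}{\mathfrak p}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\title{Norm bounds on Rudnick--Sarnak forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rudnick and Sarnak found Maass forms on compact arithmetic hyperbolic $3$-manifolds with sup norm as large as $\lambda^{1/4}$. We show that these forms have sup norm at most $\lambda^{5/16+\e}$, and that under the Ramanujan conjecture for $\GL_2$ the exponent $1/4$ is exact. For the analogous forms on compact complex hyperbolic surfaces we prove unconditionally that the exact exponent is $1/2$. The proofs bound the value of a form at an arbitrary point by a short sum of Hecke eigenvalues, indexed by the lattice points in a tube.
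\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemannian manifold of dimension $d$, and let $\phi$ be an $L^2$-normalized Laplace eigenfunction with eigenvalue $\lambda$. The local Weyl law gives $\|\phi\|_\infty\ll\lambda^{(d-1)/4}$. The sup-norm problem asks for the true exponent when $X$ is arithmetic and $\phi$ is a Hecke--Maass form. On hyperbolic surfaces, Iwaniec and Sarnak \cite{IS} obtained $5/24$ and conjectured $0$. On hyperbolic $3$-manifolds the answer is not always $0$, since Rudnick and Sarnak \cite{RS} found theta lifts that reach size $\lambda^{1/4}$ at certain rational points; see \cite{Mi,LO,BM1,BM2} for extensions. From above, amplification gives $5/12$ \cite{Ko,BHM}. One expects $1/4$ to be correct \cite{Sa}, but the literature contains no such upper bound, even for the forms of Rudnick and Sarnak.

For Eisenstein series this gap has been closed. Kelmer, Kontorovich and Lutsko \cite{KKL}, using Blomer's bounds for Epstein zeta functions \cite{Bl}, showed that the Eisenstein series of the Picard group has exponent exactly $1/4$ on compact sets. Here we pursue the same statement for the discrete spectrum, where no Epstein zeta function is available.

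Let $F$ be a totally real field of degree $r$, with adele ring $\A$ and a fixed real place $v_0$. We treat two geometries, indexed by $q\in\{1,2\}$.
\begin{itemize}
\item If $q=1$, then $(V,Q)$ is a quadratic space over $F$ of signature $(3,1)$ at $v_0$, and $G=\mathrm O(V)$. The space $\bH$ of negative lines in $V_{v_0}$ is hyperbolic $3$-space.
\item If $q=2$, then $V$ is a Hermitian space over a CM extension of $F$, of signature $(2,1)$ at $v_0$, with $Q(u)=\langle u,u\rangle$ and $G=\mathrm U(V)$. The space $\bH$ of negative complex lines in $V_{v_0}$ is the complex hyperbolic plane.
\end{itemize}
In both cases we assume that $V$ is anisotropic over $F$ and positive definite at the other real places. Thus $Q$ is a quadratic form in $2q+2$ variables, of signature $(q+2,q)$ at $v_0$, and $\dim\bH=q+2$. A compact open subgroup $K_f\subset G(\A_f)$ defines a compact orbifold
$$
X=G(F)\backslash\big(\bH\times G(\A_f)/K_f\big)=\bigsqcup_i\Gamma_i\backslash\bH,\qquad \Gamma_i=G(F)\cap x_iK_fx_i^{-1}.
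$$

A vector $u\in V$ that is negative at $v_0$ spans a point $z_u\in\bH$. Fix $n_0\in F$ negative at $v_0$ and a $K_f$-invariant Schwartz function $\Phi\geq0$ on $V(\A_f)$, and put
\begin{equation}\label{eq:P}
P(\phi)=\sum_i\ \sum_{\substack{u\in\Gamma_i\backslash V\\ Q(u)=n_0}}\frac{\Phi(x_i^{-1}u)}{|\Gamma_{i,u}|}\,\phi(z_u,x_i).
\end{equation}
This is a finite sum of point values, which we assume is not empty. In particular $\|\phi\|_\infty\gg|P(\phi)|$.

By a \emph{Hecke eigenspace} we mean a joint eigenspace in $L^2(X)$ of the Laplacian and of the Hecke operators outside a fixed, sufficiently large finite set of primes. On each Hecke eigenspace where $P$ does not vanish, $|P|$ is maximized by a unit vector that is unique up to a phase. We call this Hecke--Maass form \emph{distinguished}. (For a one-dimensional eigenspace this just means $P(\phi)\neq0$.) The argument of Rudnick and Sarnak produces distinguished forms with $\lambda\to\infty$ and
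\begin{equation}\label{eq:RS}
|P(\phi)|\geq\lambda^{q/4-o(1)}.
\end{equation}
We call any such sequence a \emph{Rudnick--Sarnak sequence}.

\begin{rem}
Forms satisfying \eqref{eq:RS} account for all but a vanishing proportion of $\sum|P(\phi)|^2$; see Theorem \ref{thm:sharp}. Period formulas such as that of Lapid and Offen \cite{LO} explain the size in \eqref{eq:RS} in terms of $L$-values at $1$, but we do not use them.
\end{rem}

\subsection{The case of hyperbolic $3$-manifolds}

Let $\vartheta$ be an exponent towards the Ramanujan conjecture for $\GL_2$ over $F$ at the finite places. The conjecture is $\vartheta=0$, and we may assume $\vartheta\leq7/64$ by \cite[Appendix 2]{Ki} and \cite{BB}.

\begin{thm}\label{thm:1}
Let $q=1$. Every distinguished form with $\lambda\geq1$ satisfies
$$
|P(\phi)|\,\|\phi\|_\infty\ \ll_\e\ \lambda^{1/2+\min(\vartheta,\,1/16)+\e}.
$$
Hence along every Rudnick--Sarnak sequence
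$$
\lambda^{1/4-o(1)}\ \leq\ \|\phi\|_\infty\ \leq\ \lambda^{5/16+o(1)}.
$$
If the Ramanujan conjecture holds for $\GL_2$ over $F$, then $\|\phi\|_\infty=\lambda^{1/4+o(1)}$ along every such sequence.
\end{thm}

\begin{rem}
The sharp exponent here is conditional, and we have not been able to remove the hypothesis. It is, however, the only hypothesis: nothing of Lindel\"of type is assumed. The exponent $5/16$ comes from the eighth moment of Hecke eigenvalues, and the same bound for the $2k$-th moment would give $\frac14+\frac1{4k}$. The theorem says nothing about forms that are not theta lifts.
\end{rem}

\subsection{The case of complex hyperbolic surfaces}

Here we determine the exponent with no hypothesis.

\begin{thm}\label{thm:2}
Let $q=2$. Every distinguished form with $\lambda\geq1$ satisfies
$$
|P(\phi)|\,\|\phi\|_\infty\ \ll_\e\ \lambda^{1+\e}.
$$
Hence $\|\phi\|_\infty=\lambda^{1/2+o(1)}$ along every Rudnick--Sarnak sequence.
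\end{thm}

Together with Theorem \ref{thm:sharp}, this shows that each such $X$ carries at least $T^{2-o(1)}$ Hecke--Maass forms with $\lambda\leq T^2$ and sup norm $\lambda^{1/2+o(1)}$. The local bound is $\lambda^{3/4}$.

\begin{rem}
Growth by some unspecified power on these surfaces follows from \cite{BM1}. The group $\mathrm{SU}(2,1)$ is among those excluded from the general upper bound \cite[Theorem 1.1]{Ma}. Upper bounds for theta lifts to $\mathrm O(8n+1,1)$ are given in \cite{MNP}. Those lifts violate the Ramanujan conjecture, whereas ours are base change and endoscopic forms, and are expected to be tempered.
\end{rem}

\subsection{Hecke eigenvalues along tubes}

Write $T=\sqrt\lambda$, and let $\lambda_\pi(n)$ be the Hecke eigenvalues of the $\GL_2$ form from which $\phi$ is lifted. A point $z\in\bH$ is a real $q$-plane in $V_{v_0}$. Let $\cT_z(h)$ be the set of lattice vectors of length at most $h$ within bounded distance of this plane. It has $O(h^q)$ elements. Up to factors $T^\e$ and rapidly decaying tails, Sections \ref{sec:theta} and \ref{sec:forms} show that
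\begin{equation}\label{eq:rough}
|P(\phi)\phi(z)|\ \ll\ T^q\max_{1\leq h\leq T}\ h^{-q}\sum_{u\in\cT_z(h)}|\lambda_\pi(Q(u))|.
\end{equation}
The sum is so short that no cancellation in it is needed. For $q=1$ it samples about $h$ of the first $h^2$ Hecke eigenvalues, which is why the Ramanujan conjecture enters. For $q=2$ it has about $h^2$ terms, so a mean square bound suffices once we know that the values $Q(u)$ rarely repeat.

The closest precedent for \eqref{eq:rough} is Nelson's formula \cite{Ne} for the values of forms on Shimura curves, obtained by unfolding a theta integral. Theta kernels were applied to sup norms, through their full $L^2$ norms, by Khayutin, Nelson and Steiner \cite{KNS}. Our kernel is a Gaussian with two very different widths. Such Gaussians play the role of the analytically continued vectors of Bernstein and Reznikov \cite{BR}.

\subsection{Values of indefinite forms on tubes}

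The repetitions among the $Q(u)$ are controlled by the following count. For a lattice $\Lambda\subset\R^N$, let $\alpha_i(\Lambda)^{-1}$ be the least covolume of a sublattice of rank $i$, with $\alpha_0=1$, and let $\alpha=\max_{0\leq i\leq N}\alpha_i$.

\begin{thm}\label{thm:count}
Let $\Lambda$ be a lattice in $\R^2\times\R^m$, whose vectors we write as $u=(u^-,u^\perp)$. For $h\geq1$, the number of pairs $u_1,u_2\in\Lambda$ with
$$
|u_j^-|\leq h,\qquad|u_j^\perp|\leq1,\qquad\big||u_1^-|^2-|u_2^-|^2\big|\leq1
$$
is $O_{m,\e}\big(\alpha(\Lambda)^2h^{2+\e}\big)$.
\end{thm}

For $m=0$ this is, up to logarithms, the count in signature $(2,2)$ used in \cite{KKL}. As there, the method is that of Eskin, Margulis and Mozes \cite{EMM}.

\subsection*{Outline}
Section \ref{sec:count} proves Theorem \ref{thm:count}. Section \ref{sec:theta} bounds the inner product of a theta series with a Hecke eigenform on $\SL_2$. Theorems \ref{thm:1} and \ref{thm:2} are deduced in Section \ref{sec:forms}, and Section \ref{sec:sharp} supplies the Rudnick--Sarnak sequences.

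\subsection*{Notation}
Implied constants may depend on $\e$ and on the fixed data $F,V,K_f,\Phi,n_0$, but not on $\phi$, $z$ or $T$. The value of $\e$ may change from line to line. We put
$$
\eta=\min(\vartheta,1/16)\quad\text{if }q=1,\qquad\eta=0\quad\text{if }q=2,
$$
and
$$
a_y=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad n_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad k_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
$$
In adelic formulas $a_y$ and $k_\theta$ are placed at $v_0$. The standard character of $F\backslash\A$ is $\psi$, and $\A^0$ denotes the adeles away from $v_0$.

For $z\in\bH$, the splitting $V_{v_0}=z^\perp\oplus z$ writes $Q$ at $v_0$ as $Q_z^+-Q_z^-$ with $Q_z^\pm\geq0$. We scale the metric of $\bH$ so that $Q_z^-(u)=|Q(u)|_{v_0}\cosh^2d(z,z_u)$ for negative $u$. Finally, $Q^0(u)$ is the sum of the values of $Q(u)$ at the real places other than $v_0$.

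\section{Counting estimate}\label{sec:count}

Let $N=m+2$, and let $\SL_2(\R)$ act on the first factor of $\R^N=\R^2\times\R^m$. The next lemma is a variant of the integral inequalities in \cite[\S5]{EMM}.

\begin{lem}\label{lem:alpha}
For $y\geq1$ we have $\int_0^{2\pi}\alpha(a_yk_\theta\Lambda)^2\,d\theta\ll_{m,\e}y^\e\alpha(\Lambda)^2$.
\end{lem}

\begin{proof}
We claim that there is $C=C(m)\geq1$ such that
\begin{equation}\label{eq:vector}
\frac12\int_{-1}^1\|a_sn_xv\|^{-2}\,dx\leq C\|v\|^{-2}
\end{equation}
for all $s\geq1$ and all nonzero $v\in\bigwedge^i\R^N$. Each exterior power is an orthogonal sum of trivial and standard representations. Keeping only the largest component of $v$, we may therefore assume $v=(v_1,v_2)\in\R^2$. Then $\|a_sn_xv\|^2=s(v_1+xv_2)^2+v_2^2/s$. If $|v_1|\geq2|v_2|$, this is at least $v_1^2/4$ for $|x|\leq1$. Otherwise we use that its reciprocal has integral $\pi/v_2^2$ over $\R$. This proves \eqref{eq:vector}.

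Fix $s\geq4$ with $C+1\leq s^\e$. Let $\mathcal A$ be the operator that averages a function of $\Lambda$ over the lattices $a_sn_x\Lambda$ with $|x|\leq1$. Let $M$ bound the norms of these $(a_sn_x)^{\pm1}$ on all exterior powers. For $0<i<N$, choose a primitive sublattice $W$ of rank $i$ with covolume $\|W\|=\alpha_i(\Lambda)^{-1}$.

If every other primitive $W'$ of rank $i$ has $\|W'\|\geq M^2\|W\|$, then $\alpha_i(a_sn_x\Lambda)=\|a_sn_xW\|^{-1}$, and \eqref{eq:vector} applies. If some $W'$ does not, the inequality $\|W\cap W'\|\,\|W+W'\|\leq\|W\|\,\|W'\|$ gives $\alpha_i^2\leq M^2\alpha_{i-j}\alpha_{i+j}$ at $\Lambda$ for some $j\geq1$. In either case
$$
\mathcal A\alpha_i^2\leq C\alpha_i^2+M^4\max_{j\geq1}\alpha_{i-j}\alpha_{i+j}.
$$
The functions $\alpha_0$ and $\alpha_N$ are invariant. Put $\delta=(NM^4)^{-1}$ and $\gamma=\sum_{i=0}^N\delta^{i(N-i)}\alpha_i^2$, so that $\gamma\asymp\alpha^2$. Since $\delta^{i(N-i)}\alpha_{i-j}\alpha_{i+j}\leq\delta^{j^2}\gamma$, we get
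$$
\mathcal A\gamma\leq(C+1)\gamma\leq s^\e\gamma.
$$

Now $a_sn_{x_\ell}\cdots a_sn_{x_1}=a_{s^\ell}n_x$ with $x=x_1+s^{-1}x_2+\dots+s^{1-\ell}x_\ell$. If the $x_j$ are independent and uniform on $[-1,1]$, then $x$ has density $1/2$ on $[-\frac12,\frac12]$. Iterating, we obtain
$$
\int_{-1/2}^{1/2}\alpha(a_yn_x\Lambda)^2\,dx\ll y^\e\alpha(\Lambda)^2,
$$
first for $y=s^\ell$ and hence for all $y\geq1$. For small $\theta$ we have $k_\theta=p_\theta n_{\tan\theta}$ with $p_\theta$ lower triangular, so that $a_yp_\theta a_y^{-1}$ is bounded. This proves the lemma on a fixed arc. Finitely many rotations of the arc cover the circle, and $\alpha$ is rotation invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Set $a=u_1+u_2$ and $b=u_1-u_2$. Then
$$
|a^-|,|b^-|\leq2h,\qquad|a^\perp|,|b^\perp|\leq2,\qquad|a^-\cdot b^-|\leq1.
$$
A lattice $\Lambda'$ has $O(\alpha(\Lambda'))$ points in a fixed ball \cite[Lemma 2]{Sc}. So the pairs with $|a^-|,|b^-|\leq1$ contribute $O(\alpha(\Lambda)^2)$. By symmetry and dyadic subdivision, it remains to count those with $H\leq|a^-|\leq2H$ and $|b^-|\leq2H$, where $1\leq H\leq2h$.

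Let $e_\theta=(\cos\theta,\sin\theta)$, and let $\nu(\theta)$ be the number of $u\in\Lambda$ with
$$
|u^-\cdot e_\theta|\leq2/H,\qquad|u^-|\leq2H,\qquad|u^\perp|\leq2.
$$
The element $a_{H^2}k_\theta$ maps this region into a fixed ball, so $\nu(\theta)\ll\alpha(a_{H^2}k_\theta\Lambda)$. If $\theta$ is within $1/(2H^2)$ of the argument of $a^-$, then $b$ is counted by $\nu(\theta)$ and $a$ is counted by $\nu(\theta+\pi/2)$. The number of pairs is therefore at most
$$
H^2\int_0^{2\pi}\nu(\theta)\nu(\theta+\pi/2)\,d\theta\ll H^{2+\e}\alpha(\Lambda)^2,
$$
by Cauchy--Schwarz and Lemma \ref{lem:alpha}.
\end{proof}

\section{Bounds on theta series}\label{sec:theta}

Fix a compact open subgroup $K'\subset\SL_2(\A_f)$ and a finite set $S$ of primes, and let $T\geq2$. Call a smooth cusp form $f$ on $\SL_2(F)\backslash\SL_2(\A)$ \emph{admissible} if
\begin{enumerate}
\item it is $K'$-invariant and a Hecke eigenfunction outside $S$;
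\item it is a lowest weight vector of weight $q+1$ at each real place $v\neq v_0$;
\item it has Casimir eigenvalue $(1+t^2)/4$ at $v_0$, with $1\leq t\leq T$.
\end{enumerate}
We do not restrict the $\mathrm{SO}(2)$-types of $f$ at $v_0$. We are free to enlarge $S$ in a way that depends only on the fixed data. Write
$$
f_n(g)=\int_{F\backslash\A}f(n_xg)\psi(-nx)\,dx\qquad(n\in F).
$$

\subsection{Fourier coefficients}

Fix a fractional ideal $\mathfrak a$ supported on $S$ and a compact set $\cC\subset\SL_2(\A^0)$. Let $\pi$ be a unitary cuspidal representation of $\GL_2(\A)$ that is unramified outside $S$. For nonzero $n\in\mathfrak a$ put
$$
c_\pi(n)=\prod_{\fp\notin S}\big|\lambda_\pi(\fp^{\operatorname{ord}_\fp n})\big|\ \prod_{\fp\in S}|n|_\fp^{-\vartheta'},\qquad\vartheta'=\vartheta+\e<\tfrac18.
$$
Then $c_\pi(n)\ll|\mathrm Nn|^{\vartheta+\e}$.

\begin{lem}\label{lem:fourier}
For each admissible $f$ there is such a $\pi$, of bounded level and analytic conductor $O(T^2)$, such that
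$$
\int_0^\infty|f_n(a_yk_\theta g^0)|^2\,\frac{dy}y\ \ll\ T^\e\,\|f\|_2^2\,\frac{c_\pi(n)^2}{|n|_{v_0}}
$$
for all nonzero $n\in\mathfrak a$, all $\theta$, and all $g^0\in\cC$.
\end{lem}

\begin{proof}
We first pass to $\GL_2$. Let $Z^+$ be the group of totally positive scalars at infinity, and let $U\subset\GL_2(\A_f)$ be a deep principal congruence subgroup. Put
$$
\tilde f(\gamma\zeta g\kappa)=f(g)\qquad(\gamma\in\GL_2(F),\ \zeta\in Z^+,\ g\in\SL_2(\A),\ \kappa\in U),
$$
and extend by zero outside this finite index subgroup of $\GL_2(\A)$. By Chevalley's theorem \cite{Ch}, we can choose $U$ so that each unit in $\det U$ is the square of a totally positive unit congruent to $1$ modulo the level of $K'$. Then $\tilde f$ is well defined and $\|\tilde f\|_2\asymp\|f\|_2$. Enlarge $S$ so that $U$ and $\psi$ are unramified, and $\cC$ is integral, outside $S$.

The cuspidal representations occurring in $\tilde f$ have the same adjoint Satake parameters outside $S$. By \cite[Theorem 4.1.2]{Ram} they are twists of one another. The twisting characters have bounded conductor and finite order at infinity. So $O(1)$ representations occur, all with the same $c_\pi$, and we may assume that $\tilde f$ lies in a single $\pi$. The vectors allowed at the places other than $v_0$ span a space of bounded dimension, so we may also assume that $\tilde f$ is a pure tensor.

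Let $W=\prod W_v$ be its Whittaker function, so that $f_n(g)=W(\diag(n,1)g)$. Normalize $W_\fp(1)=1$ for $\fp\notin S$. At the remaining places other than $v_0$, normalize the Kirillov norm
$$
\|W_v\|^2=\int_{F_v^\times}|W_v(\diag(y,1))|^2\,d^\times y
$$
to be $1$. The Rankin--Selberg formula and the lower bound $L^S(1,\pi,\mathrm{Ad})\gg T^{-\e}$ (see \cite{HL} and \cite[\S2.2]{MV}) give
$$
\|W_{v_0}\|^2\asymp\frac{\|\tilde f\|_2^2}{L^S(1,\pi,\mathrm{Ad})}\ll T^\e\|f\|_2^2.
$$

Consider the factors of $W(\diag(n,1)a_yk_\theta g^0)$ away from $v_0$. At $\fp\notin S$ the absolute value is $|\lambda_\pi(\fp^{\operatorname{ord}_\fp n})|\,|n|_\fp^{1/2}$. At $\fp\in S$ it is $O(|n|_\fp^{1/2-\vartheta'})$, by the uniform bound for Whittaker functions of unit vectors of bounded level \cite[Proposition 3.2.3]{MV}. At a real place $v\neq v_0$ it is $\ll|n|_v^{(q+1)/2}e^{-c|n|_v}\ll|n|_v^{1/2}$. By the product formula, these factors together are $O(c_\pi(n)|n|_{v_0}^{-1/2})$.

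At $v_0$ the Kirillov norm is invariant under $k_\theta$. Hence
$$
\int_0^\infty|W_{v_0}(\diag(ny,1)k_\theta)|^2\,\frac{dy}y\leq\|W_{v_0}\|^2,
$$
and the lemma follows.
\end{proof}

\begin{lem}\label{lem:eighth}
For $\pi$ as in Lemma \ref{lem:fourier} and $x\geq1$, the sum of $c_\pi(n)^8$ over the principal ideals $(n)\subset\mathfrak a$ of norm at most $x$ is $O(x(xT)^\e)$.
\end{lem}

\begin{proof}
It suffices to bound the corresponding Euler product at $s=1+\e$ by $T^\e$. The factors in $S$ are bounded because $8\vartheta'<1$. For $\fp\notin S$ let $\rho_\fp\geq1$ be the larger absolute value of the two Satake parameters. Then $|\lambda_\pi(\fp^j)|\leq(j+1)\rho_\fp^j$ and $\rho_\fp^8\leq\mathrm N\fp^{7/8}$, so the factor at $\fp$ is $1+O(\rho_\fp^8\mathrm N\fp^{-s})$. Also $\rho_\fp^8\leq1+|\lambda_\pi(\fp^4)|^2$.

By \cite{Ki,KS}, $\mathrm{Sym}^4\pi$ is an isobaric sum of unitary cuspidal representations $\Pi_i$, whose analytic conductors are $T^{O(1)}$. The Euler product is thus at most a fixed power of $\zeta_F(s)\prod_iL(s,\Pi_i\times\tilde\Pi_i)$. Li's theorem \cite{Li} bounds each of these $L$-values by $O_{\e,\e'}(T^{\e'})$ for every $\e'>0$.
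\end{proof}

\subsection{Sums over tubes}

Fix a lattice $L\subset V$, choose $\mathfrak a$ to contain $Q(L)$, and let $z$ range over a fixed compact subset of $\bH$. For $h,B\geq1$ put
$$
\cT_z(h,B)=\{u\in L\setminus\{0\}:\ Q_z^-(u)\leq h^2,\ \ Q_z^+(u)+Q^0(u)\leq B^2\}.
$$
Since $V$ is anisotropic, $Q$ does not vanish on this set.

\begin{lem}\label{lem:tube}
We have
$$
\sum_{u\in\cT_z(h,B)}c_\pi(Q(u))\ \ll\ B^{O(1)}(hT)^\e\,h^{q+2\eta}.
$$
\end{lem}

\begin{proof}
In this proof $\lesssim$ hides a factor $B^{O(1)}(hT)^\e$. The norm $Q_z^-+Q_z^++Q^0$ identifies $L$ with a lattice in $\R^q\times\R^m$ whose nonzero vectors have length $\gg1$. Hence $\#\cT_z(h,B)\lesssim h^q$.

Let $\mu(n)$ be the number of $u\in\cT_z(h,B)$ with $Q(u)=n$. It is supported on the set $\mathcal N$ of nonzero $n\in\mathfrak a$ with $|n|_{v_0}\leq h^2+B^2$ and $|n|_v\leq B^2$ at the other real places. This set has $\lesssim h^2$ elements. It contains $O(\log^{r-1}(2hB))$ generators of any one ideal, so Lemma \ref{lem:eighth} gives
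\begin{equation}\label{eq:moments}
\sum_{n\in\mathcal N}c_\pi(n)^8\lesssim h^2,\qquad\text{and hence}\qquad\sum_{n\in\mathcal N}c_\pi(n)^2\lesssim h^2.
\end{equation}

Let $q=1$. The pointwise bound for $c_\pi$ shows that the sum is $\lesssim h^{1+2\vartheta}$. Moreover, the value of $Q(u)$ confines $Q_z^-(u)^{1/2}$ to an interval of length $B$, so $\mu(n)\lesssim1$. H\"older's inequality and \eqref{eq:moments} then give
$$
\sum_n\mu(n)c_\pi(n)\leq\Big(\sum_n\mu(n)\Big)^{7/8}\Big(\sum_n\mu(n)c_\pi(n)^8\Big)^{1/8}\lesssim h^{9/8}.
$$

Let $q=2$. If $u_1,u_2\in\cT_z(h,B)$ and $Q(u_1)=Q(u_2)$, then $|Q_z^-(u_1)-Q_z^-(u_2)|\leq B^2$. Theorem \ref{thm:count}, applied to the lattice $B^{-1}L$, gives $\sum\mu(n)^2\lesssim h^2$. By Cauchy--Schwarz and \eqref{eq:moments}, the sum is $\lesssim h^2$.
\end{proof}

\subsection{Unfolding}

Let $\omega$ be the Weil representation of $\SL_2(\A)$ attached to $(V,Q)$ and $\psi$. At the infinite places we use the Gaussian
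$$
\Psi_z(u)=T^{-q/2}\exp\Big(-2\pi\big(Q_z^+(u)+T^{-2}Q_z^-(u)+Q^0(u)\big)\Big).
$$
For a fixed Schwartz function $\Phi'$ on $V(\A_f)$, set
$$
\Theta_z(g)=\sum_{u\in V}\omega(g)(\Psi_z\otimes\Phi')(u).
$$

\begin{prop}\label{prop:theta}
For admissible $f$, and $z$ in a fixed compact set,
$$
|\langle\Theta_z,f\rangle|\ \ll\ T^{q/2-1+2\eta+\e}\,\|f\|_2.
$$
\end{prop}

\begin{proof}
We begin by writing the constant function as a series that can be unfolded. Let $\varphi\mapsto\hat\varphi$ be the Fourier transform on $\A^2$ with respect to the determinant pairing. It commutes with $\SL_2(\A)$. Choose a Schwartz function with $\varphi(0)-\hat\varphi(0)=1$. Poisson summation gives
\begin{equation}\label{eq:one}
\sum_{\xi\in F^2\setminus\{0\}}(\hat\varphi-\varphi)(\xi g)=1.
\end{equation}
Put $\Xi(g)=\sum_{c\in F^\times}(\hat\varphi-\varphi)((0,c)g)$. This function is left invariant under $n_x$ for all $x\in\A$, and under the rational Borel subgroup $\mathbf B(F)$. By \eqref{eq:one}, its translates over $\mathbf B(F)\backslash\SL_2(F)$ sum to $1$.

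For $g^0$ in a compact set and any $A>0$, we have
\begin{equation}\label{eq:Xi}
\Xi(a_yk_\theta g^0)\ll_A\min(1,y)^A.
\end{equation}
For $y\leq1$ this follows from the rapid decay of $\varphi$ and $\hat\varphi$. For $y\geq1$ it follows from \eqref{eq:one}, in which the terms with $\xi_1\neq0$ contribute $O(y^{-A})$.

Insert \eqref{eq:one} into the inner product and unfold. This is legitimate because $\Theta_z\bar f$ decays rapidly. Now apply Parseval's identity on $F\backslash\A$, and use the Iwasawa decomposition together with the compactness of the norm one idele class group. For a fixed compact $\cC\subset\SL_2(\A^0)$, we get
\begin{multline}\label{eq:unfold}
|\langle\Theta_z,f\rangle|\ll\sup_{g^0\in\cC}\ \sum_{u\neq0}\int_0^{2\pi}\!\!\int_0^\infty\min(1,y)^A\,\big|\omega(a_yk_\theta g^0)(\Psi_z\otimes\Phi')(u)\big|\\
\times\big|f_{Q(u)}(a_yk_\theta g^0)\big|\,\frac{dy}{y^2}\,d\theta.
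\end{multline}
The term $u=0$ is absent because $f$ is cuspidal.

On a positive definite space of dimension $\ell$, an element $g\in\SL_2(\R)$ maps the Gaussian $(\operatorname{Im}\tau)^{\ell/4}e^{2\pi i\tau Q}$ to the one with parameter $g\tau$, up to a constant of modulus $1$. The complex conjugate statement holds on a negative definite space. At $v_0$ our Gaussian has parameter $i$ on $z^\perp$ and $iT^{-2}$ on $z$. The rotation $k_\theta$ fixes the first and moves the second to a point with imaginary part
$$
\beta(\theta)=\frac{T^{-2}}{\cos^2\theta+T^{-4}\sin^2\theta}\ \geq\ T^{-2}.
$$
Write $R(u)=Q_z^+(u)+T^{-2}Q_z^-(u)$. For a fixed lattice $L$ and a fixed $c>0$, it follows that
\begin{equation}\label{eq:gauss}
\big|\omega(a_yk_\theta g^0)(\Psi_z\otimes\Phi')(u)\big|\ll y^{(q+1)/2}\beta(\theta)^{q/4}e^{-2\pi yR(u)}e^{-cQ^0(u)}\,1_L(u).
\end{equation}
Since $q\leq2$, we have $\int_0^{2\pi}\beta(\theta)^{q/4}d\theta\ll T^{-q/2}\log T$.

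We treat the integral over $y$ by Cauchy--Schwarz, using Lemma \ref{lem:fourier} and the bound
$$
\int_0^\infty\min(1,y)^{2A}y^{q-1}e^{-4\pi yR}\,\frac{dy}y\ll R^{1-q-\e}(1+R)^{-A}.
$$
Then \eqref{eq:unfold} and \eqref{eq:gauss} give
\begin{equation}\label{eq:sum}
|\langle\Theta_z,f\rangle|\ll T^{-q/2+\e}\|f\|_2\sum_{u\in L\setminus\{0\}}\frac{c_\pi(Q(u))}{|Q(u)|_{v_0}^{1/2}}\cdot\frac{e^{-cQ^0(u)}}{R(u)^{(q-1+\e)/2}\,(1+R(u))^{A/2}}.
\end{equation}

Group the vectors according to the powers of two $h,B\geq1$ with
$$
\max(1,Q_z^-(u))\asymp h^2,\qquad\max(1,Q_z^+(u)+Q^0(u))\asymp B^2.
$$
As $Q(u)$ is a nonzero element of a fixed fractional ideal, $|Q(u)|_{v_0}\gg B^{-2(r-1)}$. Also $Q_z^-(u)\leq|Q(u)|_{v_0}+O(B^2)$. Together these give
$$
|Q(u)|_{v_0}\gg B^{-2r}h^2,\qquad R(u)\geq T^{-2}|Q(u)|_{v_0}\gg B^{-2r}(h/T)^2.
$$
Furthermore $e^{-cQ^0(u)}(1+R(u))^{-A/2}\ll(B+h/T)^{-A}$. By Lemma \ref{lem:tube}, this group of vectors contributes
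$$
\ll\ T^{q-1+\e}\,h^{2\eta+\e}\,B^{O(1)}(B+h/T)^{-A}
$$
to the sum in \eqref{eq:sum}, where the exponent $O(1)$ does not depend on $A$. For large $A$, the total over $h$ and $B$ is $O(T^{q-1+2\eta+\e})$, as required.
\end{proof}

\section{Bounds on Maass forms: Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:forms}

Let $\cH$ be a Hecke eigenspace with eigenvalue $\lambda=T^2=q^2+t^2$, which we may assume large. For an orthonormal basis $\{\phi_j\}$ of $\cH$, put
$$
\mathcal K(z)=\sum_j\overline{P(\phi_j)}\,\phi_j(z).
$$
If $\phi\in\cH$ is distinguished, then $P$ vanishes on its orthogonal complement in $\cH$, so $\mathcal K=\overline{P(\phi)}\,\phi$. Both theorems therefore follow from the estimate
\begin{equation}\label{eq:goal}
\mathcal K(z)\ll T^{q+2\eta+\e}\qquad(z\in X).
\end{equation}

\subsection{The theta kernel}

Let $G'=\SL_2$ if $q=1$. If $q=2$, let $G'$ be the quasi-split group $\mathrm U(1,1)$, whose derived group is $\SL_2$. The representation $\omega$ extends to the dual pair $G'(\A)\times G(\A)$, with $G$ acting linearly on $V$. For $g\in G'(\A)$ and a point $(w,x_i)$ of $X$, abbreviated to $w$, put
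$$
\Theta(g,w)=\sum_{u\in V}\omega(g)\big(\Psi_w\otimes\Phi(x_i^{-1}\,\cdot\,)\big)(u).
$$
We use two standard facts.
\begin{enumerate}
\item[(a)] At almost every prime, each spherical Hecke operator of $G$ acts on $\Theta$ as some spherical Hecke operator of $G'$ does, and conversely \cite[\S7]{Ho}, \cite{Ral}.
\item[(b)] The Laplacian in $w$ acts on $\Theta$ as an affine function of the Casimir operator of $\SL_2(F_{v_0})$. The eigenvalue $q^2+t^2$ corresponds to $(1+t^2)/4$ \cite{Pr}.
\end{enumerate}

Fix $z\in X$, and let $f$ be the value at $z$ of the projection of $\Theta$ to $\cH$:
$$
f(g)=\sum_j\phi_j(z)\int_X\Theta(g,w)\overline{\phi_j(w)}\,dw.
$$
Since $V$ is anisotropic, the constant term of $\Theta$ comes from $u=0$ alone and does not depend on $w$. It is orthogonal to $\cH$, so $f$ is a cusp form. By (a) and (b), $f$ is an eigenfunction of the Hecke and Casimir operators, with eigenvalues matching those of $\cH$.

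These operators are normal. Applying (a) and (b) again, we see that the function $w\mapsto\langle\Theta(\cdot,w),f\rangle$ lies in $\cH$. Expanding it in the basis $\{\phi_j\}$ and evaluating at $z$ gives
\begin{equation}\label{eq:proj}
\langle\Theta(\cdot,z),f\rangle=\|f\|_2^2,
\end{equation}
where the inner product is over $G'(F)\backslash G'(\A)$.

When $q=2$, the functions $\Theta\bar f$ and $|f|^2$ are invariant under a fixed compact open subgroup and under the center of $G'$ at infinity. The determinants of these elements form a subgroup of finite index in $\mathrm U(1)(F)\backslash\mathrm U(1)(\A)$. So the integrals in \eqref{eq:proj} are fixed positive combinations of integrals over finitely many translates $\SL_2(F)\backslash\SL_2(\A)g_k$, with $g_k\in G'(\A_f)$ and $g_1=1$. When $q=1$ there is only the translate $g_1=1$.

On each translate, $\Theta(\cdot,z)$ is a series $\Theta_z$ as in Section \ref{sec:theta}, with $\Phi'$ in a fixed finite list. The restriction of $f$ is admissible, since the Gaussian at $v\neq v_0$ is a lowest weight vector of weight $q+1$. Proposition \ref{prop:theta} and \eqref{eq:proj} now give
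\begin{equation}\label{eq:upper}
\|f\|_2\ll T^{q/2-1+2\eta+\e}.
\end{equation}

\subsection{Recovering the period}

We compute the Fourier coefficient of $f$ of index $n_0$. Let $\sigma=2\pi|n_0|_{v_0}$. If $Q(u)=n_0$ and $\rho=d(w,z_u)$, then the term of $u$ in $\Theta(a_y,w)$ is a fixed positive multiple of
$$
\Phi(x_i^{-1}u)\,y^{(q+1)/2}\,T^{-q/2}\exp\big(-\sigma y(\sinh^2\rho+T^{-2}\cosh^2\rho)\big).
$$
Let $s_\lambda(\rho)$ be the spherical function on $\bH$ with eigenvalue $\lambda$. Unfold the integral over $X$ along the orbits in \eqref{eq:P}, and average $\bar\phi_j$ over spheres about $z_u$. This gives
$$
f_{n_0}(a_y)=c\,\mathcal K(z)\,y^{(q+1)/2}\,T^{-q/2}e^{-\sigma y/T^2}\int_0^\infty e^{-\sigma y(1+T^{-2})\sinh^2\rho}\,s_\lambda(\rho)J(\rho)\,d\rho,
$$
where $c>0$ is fixed and $J(\rho)=\sinh^{q+1}\rho\,\cosh^{q-1}\rho$ is the radial volume density.

We have $(Js_\lambda')'=-\lambda Js_\lambda$ and $|s_\lambda|\leq1$, and $J$ is increasing. Hence $|s_\lambda(\rho)-1|\leq T^2\rho^2$. If $C$ is a large fixed constant and $CT^2\leq y\leq2CT^2$, the integral is therefore $\asymp y^{-(q+2)/2}$, and
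\begin{equation}\label{eq:lower}
|f_{n_0}(a_y)|\asymp T^{-q/2-1}|\mathcal K(z)|.
\end{equation}
Apply Lemma \ref{lem:fourier} with $n=n_0$, noting that $c_\pi(n_0)\ll1$. With \eqref{eq:lower} and \eqref{eq:upper}, it gives
$$
|\mathcal K(z)|\ll T^{q/2+1+\e}\|f\|_2\ll T^{q+2\eta+\e}.
$$
This is \eqref{eq:goal}, so Theorems \ref{thm:1} and \ref{thm:2} are proved. \qed

\section{Sharpness}\label{sec:sharp}

It remains to show that Rudnick--Sarnak sequences exist on every $X$ above. The existence argument is that of \cite{RS}, in the form given in \cite{BM2}. Our upper bounds add a lower bound for the number of forms it produces.

\begin{thm}\label{thm:sharp}
There is $C_0>0$ with the following property for all large $T$. Among the distinguished forms with $T<\sqrt\lambda\leq T+C_0$, those satisfying
\begin{equation}\label{eq:large}
|P(\phi)|\geq T^{q/2}(\log T)^{-r}
\end{equation}
contribute all but a proportion $O((\log T)^{-r})$ of $\sum|P(\phi)|^2$. Their number is $\gg_\e T^{1-2\eta-\e}$.
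\end{thm}

\begin{proof}
Apply H\"ormander's local Weyl law \cite{Hor} on a finite manifold cover of $X$. The spectral function is $cT^{q+2}+O(T^{q+1})$ on the diagonal, and $O(T^{q+1})$ at two fixed distinct points. The weights in \eqref{eq:P} are nonnegative, so
$$
\sum_{\sqrt\lambda\leq T}|P(\phi)|^2=c_PT^{q+2}+O(T^{q+1}),\qquad c_P>0.
$$
Here the sum over an orthonormal basis equals the sum over distinguished forms. If $C_0$ is large, the sum over our window is therefore $\asymp T^{q+1}$.

Next we count the distinguished forms in the window. For each of them, choose $z$ with $\mathcal K(z)\neq0$. By \eqref{eq:lower}, the cusp form $f$ of Section \ref{sec:forms} is nonzero. Under $\SL_2(F_{v_0})$ it generates a sum of principal series, from which we choose a nonzero vector of weight $0$ or $1$. Vectors from different Hecke eigenspaces are linearly independent by (a) and (b). They have a fixed level and a fixed central character at infinity when $q=2$, so they are determined by their restrictions to the translates $\SL_2(\A)g_k$.

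The space of cusp forms on $\SL_2(F)\backslash\SL_2(\A)$ of fixed level and weights, holomorphic at each $v\neq v_0$ and with spectral parameter $T/2+O(1)$ at $v_0$, has dimension $O(T(\log T)^r)$. This is the bound for the cuspidal spectrum of $\mathrm{Sp}_{2m}$ proved in \cite{BM2}, in the case $m=1$. So the window contains $O(T(\log T)^r)$ distinguished forms.

Those that fail \eqref{eq:large} thus contribute $O(T^{q+1}(\log T)^{-r})$, which proves the first claim. By \eqref{eq:goal}, each remaining form contributes
$$
|P(\phi)|^2\ll|P(\phi)|\,\|\phi\|_\infty\ll T^{q+2\eta+\e},
$$
which proves the second.
\end{proof}

\end{document}
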